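\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\oti}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\vep}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Classification by weak Morita equivalence]
{Classification of subfactors and Kac algebra actions by weak Morita equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
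\subjclass[2020]{Primary 46L10; Secondary 46L37, 46L40}

\begin{document}

\begin{abstract}
We prove that two II$_1$ factors, or two subfactors of any index, become isomorphic after tensoring with the AFD factor of type II$_1$ if and only if they are linked by a correspondence which is invertible up to weak containment. No amenability is assumed. As a consequence, we characterize stable conjugacy of minimal actions of an arbitrary compact Kac algebra on arbitrary II$_1$ factors. The proof combines a F\o lner type theorem for correspondences, Haagerup's theorem on almost unitary equivalence, and an intertwining argument for Markov maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is a classification theorem for factors, subfactors and actions which has no amenability hypothesis. Let $R$ be the approximately finite dimensional (AFD) factor of type II$_1$. We call II$_1$ factors $M$ and $N$ \emph{weakly Morita equivalent} if there are bimodules ${}_MH_N$ and ${}_NK_M$ such that $H\oti_NK$ is weakly equivalent to $L^2(M)$ and $K\oti_MH$ is weakly equivalent to $L^2(N)$. This asks only that certain $C^*$-norms on $M\odot M^{\mathrm{op}}$ and on $N\odot N^{\mathrm{op}}$ coincide. We prove that it holds if and only if
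\[
M\oti R\cong N\oti R.
\]
Moreover, the weak equivalence classes of such bimodules $H$ correspond bijectively to the isomorphisms, taken modulo approximately inner automorphisms. The same is true for inclusions of any index (Theorem \ref{thm: main}). The criterion also applies to actions of any compact Kac algebra with factorial fixed point algebras (Theorem \ref{thm: kac}) and to actions of any countable group (Corollary \ref{cor: group}).

The classical theorems in this field are uniqueness theorems under an amenability assumption. They include Connes's theorem on injective factors \cite{Co}, Ocneanu's on actions of amenable groups \cite{Oc}, Popa's on amenable subfactors \cite{Po2}, and the theorem of Masuda and Tomatsu on minimal actions of a compact Kac algebra with amenable dual \cite{MT}. Centrally free actions of amenable tensor categories were classified in \cite{To}, and flows in \cite{HM}. Without amenability, the algebraic invariants are insufficient \cite{Jo,BNP,BV}. Bisch and Nicoara have recently found a continuum of hyperfinite subfactors with the same Temperley--Lieb--Jones standard invariant which remain nonisomorphic after tensoring with $R$ \cite{BN}. Thus a general classification needs an analytic invariant. Our theorem shows that, after tensoring with $R$, weak containment of correspondences is enough.

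Two special cases are due to Connes \cite{Co}. When the second factor is $\C$, the theorem says that a semidiscrete II$_1$ factor $M$ satisfies $M\oti R\cong R$. When the bimodule comes from an automorphism, it gives his description of approximately inner automorphisms. Weak containment and amenability of bimodules were developed in \cite{CJ,Po1,AD}. Bannon, Marrakchi and Ozawa studied inclusions $N\subset M$ for which $L^2(\ip{M,e_N})$ is weakly equivalent to $L^2(M)$, and drew rigidity consequences when $M$ is full \cite{BMO}. We are not aware of an earlier isomorphism theorem for general weakly invertible bimodules, even without subfactors or actions.

Our method comes from Haagerup's proof that injective factors are AFD \cite{Ha1,Ha2}. His argument goes back and forth between a factor and matrix algebras. We replace the matrix algebras by a second, arbitrary factor, and keep track of the correspondence from which each completely positive map arises. The containment $L^2(M)\prec H\oti_NK$ yields trace preserving, almost multiplicative maps from $M$ into $N\oti R$, by the Day--Namioka--Connes trick. The opposite containment makes the composition of two such maps almost inner, by Haagerup's theorem. An intertwining argument in the style of Elliott \cite{El} and Evans--Kishimoto \cite{EK} then gives an isomorphism. All corrections are made by unitaries of the smaller factor, so the argument respects inclusions and actions.

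In particular, we use no Rohlin type theorem and no 2-cohomology vanishing. In the last subsection we verify the criterion for minimal actions on $R$, which gives a short proof of the main theorem of \cite{MT}. We also obtain isomorphism theorems for co-amenable inclusions and for existentially closed factors.

The criterion is analytic, and we do not claim a computable list of invariants. Nor does it settle the existence problems of the subject. We do not determine which indices or standard invariants occur for irreducible subfactors of $R$, or whether a nonamenable invariant which occurs must occur twice \cite[Problem 5.4.7]{Po2}.

\section{Preliminaries}

\subsection{Notations}
Hilbert spaces and preduals are separable, except for ultrapowers. Inner products are linear in the second variable. We write $\oti$ for the von Neumann tensor product, $\odot$ for the algebraic one, and $H^\infty$ for a countable multiple of $H$.

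A \emph{pair} $\bM=(A\subset M)$ consists of a von Neumann algebra $M$, a faithful normal tracial state $\tau$ on $M$, and a unital subalgebra $A$ which is a factor. The trace preserving conditional expectation onto $A$ is $E_A$. An \emph{isomorphism} from $\bM$ to $\bN=(B\subset N)$ is a trace preserving isomorphism $M\to N$ carrying $A$ onto $B$. We denote by $\overline{\Int}(\bM)$ the group of automorphisms of $\bM$ which are pointwise $\|\cdot\|_2$-limits of maps $\Ad u$ with $u\in U(A)$. We put $\bM\oti R=(A\oti R\subset M\oti R)$. A finite factor $M$ is regarded as the pair $(M\subset M)$.

We will use twice the function $f(t)=\min(1,t^{-1/2})$ on $[0,\infty)$. It satisfies
\begin{equation}\label{eq: f}
tf(t)^2=\min(t,1),\qquad t(1-f(t))^2\leq|t-1|.
\end{equation}

\subsection{Correspondences between pairs}

\begin{defn}
A \emph{correspondence} from $\bM$ to $\bN$ is a nonzero normal $M$-$N$-bimodule $H$ together with a closed $A$-$B$-subbimodule $H_0$ such that $H_0N$ is total in $H$ and
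\[
\ip{\xi,x\eta}=\ip{\xi,E_A(x)\eta},\qquad
\ip{\xi,\eta y}=\ip{\xi,\eta E_B(y)}
\]
for all $\xi,\eta\in H_0$, $x\in M$ and $y\in N$.
\end{defn}

If $A=M$ and $B=N$, this is just a bimodule. In general, write the right $B$-module $H_0$ as $q(\ell^2\oti L^2(B))$ for a projection $q\in B(\ell^2)\oti B$. The second identity and totality give $H=q(\ell^2\oti L^2(N))$. The left action is then a normal $*$-homomorphism $\pi\colon M\to B(\ell^2)\oti N$ with $\pi(1)=q$ and
\begin{equation}\label{eq: normal}
(\id\oti E_B)\circ\pi=\pi\circ E_A.
\end{equation}
Conversely, every nonzero normal $*$-homomorphism satisfying \eqref{eq: normal} defines a correspondence. We call $\pi$ a \emph{normal form} of $H$. The right bounded vectors of $H_0$ are the bounded columns $\xi=q\xi$ with entries in $B$, and they are dense in $H_0$.

Let $K$ be a correspondence from $\bN$ to a third pair, with normal form $\pi'$. The \emph{composition} $H\bt K$ is the correspondence with normal form $(\id\oti\pi')\circ\pi$. Its bimodule is $H\oti_NK$. The space $(H\bt K)_0$ is the closed span of the vectors $\xi\oti\eta$, where $\xi\in H_0$ is right bounded and $\eta\in K_0$, and
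\begin{equation}\label{eq: fusion}
\ip{\xi\oti\eta,\,x(\xi'\oti\eta')z}=\ip{\eta,(\xi^*\pi(x)\xi')\eta'z}.
\end{equation}
Composition is associative. Its unit $L^2(\bM)$ is $L^2(M)$ with the subspace $L^2(A)$. An isomorphism $\theta$ of pairs is the normal form of a correspondence, which we denote by $L^2(\theta)$.

\subsection{Weak containment}

\begin{defn}\label{defn: weak}
Let $H$ and $H'$ be correspondences from $\bM$ to $\bN$. We write $H\prec H'$ if, for all $\xi_1,\dots,\xi_n\in H_0$, finite sets $F\subset M$ and $G\subset N$, and $\vep>0$, there are $\eta_1,\dots,\eta_n\in(H_0')^\infty$ with
\[
|\ip{\xi_i,x\xi_jy}-\ip{\eta_i,x\eta_jy}|<\vep
\qquad(x\in F,\ y\in G,\ 1\leq i,j\leq n).
\]
We write $H\sim H'$ if $H\prec H'$ and $H'\prec H$. We say that $H$ is \emph{weakly invertible} if there is a correspondence $K$ from $\bN$ to $\bM$ with
\[
H\bt K\sim L^2(\bM),\qquad K\bt H\sim L^2(\bN).
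\]
\end{defn}

For factors, $\prec$ is the usual weak containment of bimodules. The relation is transitive. To verify it, it suffices to take the $\xi_i$ from a total subset of $H_0$. If one vector generates $H_0$ as an $A$-$B$-bimodule, it suffices to approximate the coefficient of that vector.

\begin{lem}\label{lem: continuity}
If $H\prec H'$, then $K\bt H\prec K\bt H'$ and $H\bt K\prec H'\bt K$ whenever the compositions are defined.
\end{lem}

\begin{proof}
By \eqref{eq: fusion}, the coefficients of elementary tensors in $(K\bt H)_0$ are coefficients of $H$. Replacing the vectors of $H_0$ by their approximants gives the first assertion.

For the second, use the dense subspace of left $B$-bounded vectors $\eta\in K_0$. They are left $N$-bounded, because $\|y\eta\|^2=\ip{\eta,E_B(y^*y)\eta}$. For two such vectors and $\xi,\xi'\in H_0$ we have
\[
\ip{\xi\oti\eta,\,x(\xi'\oti\eta')z}=\ip{\xi,x\xi'y},
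\]
where $y\in N$ is the left $N$-valued inner product of $\eta'z$ and $\eta$. Since $y$ does not depend on $H$, the same replacement applies.
\end{proof}

The space $L^2(M\oti R)$ with the subspace $L^2(A\oti R)$ is a correspondence $I_{\bM}$ from $\bM$ to $\bM\oti R$. It is also a correspondence $J_{\bM}$ from $\bM\oti R$ to $\bM$.

\begin{lem}\label{lem: IJ}
One has $I_{\bM}\bt J_{\bM}\sim L^2(\bM)$ and $J_{\bM}\bt I_{\bM}\sim L^2(\bM\oti R)$.
\end{lem}

\begin{proof}
The first composition is a multiple of $L^2(\bM)$. The second is $L^2(M)\oti L^2(R)\oti L^2(R)$, where $R$ acts from the left on the second leg and from the right on the third. Its distinguished subspace is generated by $1\oti1\oti1$, whose coefficient is $(x,y)\mapsto\tau((\id\oti\tau)(x)y)$.

Take increasing matrix subalgebras $Q_n\subset R$ with dense union. If $(e_{ij})$ are matrix units of $Q_n$, then the vector $\sum_{i,j}1\oti e_{ij}\oti e_{ji}$ has coefficient $\tau((\id\oti E_{Q_n})(x)y)$, which tends to $\tau(xy)$. Hence $L^2(\bM\oti R)\prec J_{\bM}\bt I_{\bM}$.

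Conversely, $\id\oti E_{Q_n'\cap R}$ is a finite average of maps $\Ad(1\oti w)$ with $w\in U(Q_n)$. It converges to $\id\oti\tau$ pointwise in $\|\cdot\|_2$. This gives the opposite containment.
\end{proof}

\subsection{Markov maps}
A \emph{Markov map} $\phi\colon\bM\to\bN$ is a unital completely positive trace preserving map with $\phi\circ E_A=E_B\circ\phi$. It is normal and contracts $\|\cdot\|_2$. Its \emph{defect}
\[
d_\phi(x)=\big(\|x\|_2^2-\|\phi(x)\|_2^2\big)^{1/2}
\]
is a seminorm on $M$, and
\begin{equation}\label{eq: defect}
d_{\psi\circ\phi}(x)^2=d_\phi(x)^2+d_\psi(\phi(x))^2.
\end{equation}

\begin{defn}
We say that $\phi$ is \emph{subordinate} to a correspondence $H$, and write $\phi\prec H$, if there is a net $\xi_\nu\in H_0^\infty$ with
\[
\ip{\xi_\nu,x\xi_\nu y}\to\tau(\phi(x)y)\qquad(x\in M,\ y\in N).
\]
We say that $H$ has the \emph{F\o lner property} if, for every finite $F\subset M$ and $\delta>0$, there is a Markov map $\phi\prec H$ with $d_\phi<\delta$ on $F$.
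\end{defn}

\begin{lem}\label{lem: subordinate}
\begin{enumerate}
\item If $\phi\prec H$ and $H\prec H'$, then $\phi\prec H'$.
\item The set of Markov maps subordinate to $H$ is closed under pointwise $\|\cdot\|_2$-limits and under $\phi\mapsto\Ad u\circ\phi$ for $u\in U(B)$.
\item If $\phi\prec H$ and $\psi\prec K$, then $\psi\circ\phi\prec H\bt K$.
\item For an isomorphism $\theta$, one has $\theta\prec H$ if and only if $L^2(\theta)\prec H$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) and the first part of (2) follow from the definitions. For the second part of (2), replace $\xi_\nu$ by $\xi_\nu u^*$. Assertion (4) holds because the vector $1$ generates $L^2(\theta)_0$.

For (3), let $\psi^*$ be the adjoint Markov map, so that $\tau(\psi(y)z)=\tau(y\psi^*(z))$. Given finitely many $x$ and $z$, choose a right bounded $\xi\in H_0^\infty$ such that $\tau(\phi(x)\psi^*(z))$ is close to
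\[
\ip{\xi,x\xi\psi^*(z)}=\tau\big(\psi(\xi^*\pi(x)\xi)z\big).
\]
Then choose $\eta\in K_0^\infty$ such that this number is close to $\ip{\eta,(\xi^*\pi(x)\xi)\eta z}$. By \eqref{eq: fusion}, the latter is a coefficient of $\xi\oti\eta$.
\end{proof}

\section{Approximate innerness of Markov maps}

In this section we show that a Markov map which is subordinate to $L^2(\bM)$ is close to an inner automorphism on any finite set where its defect is small. We need the following result, which is \cite[Theorem 2.3]{Ha2} with $n=1$.

\begin{thm}[Haagerup]\label{thm: haagerup}
For every $\vep>0$ there is $\delta>0$ with the following property. Let $A$ be a von Neumann algebra, and let $\xi,\eta$ be unit vectors in a normal Hilbert $A$-bimodule. Suppose that a family $(a_i)$ in $A$ satisfies
\[
\sum_ia_i^*a_i=\sum_ia_ia_i^*=1,\qquad\sum_i\|a_i\xi-\eta a_i\|^2<\delta.
\]
Then there is $u\in U(A)$ with $\|u\xi-\eta u\|<\vep$.
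\end{thm}

The next lemma supplies such a family. It is here that preservation of the trace is used.

\begin{lem}\label{lem: stochastic}
Let $\psi\colon\bM\to\bM$ be a Markov map with $\psi\prec L^2(\bM)$. For every finite $S\subset M\times M$ and $\vep>0$, there is a countable family $(a_i)$ in $A$ with $\sum_ia_i^*a_i=\sum_ia_ia_i^*=1$ and
\[
\Big|\tau(\psi(x)y)-\sum_i\tau(a_i^*xa_iy)\Big|<\vep\qquad((x,y)\in S).
\]
\end{lem}

\begin{proof}
\textbf{Step A}. We make the two marginals close to $1$ in norm.

For $\xi=(\xi_i)\in L^2(A)^\infty$, put $k=\sum_i\xi_i\xi_i^*$ and $l=\sum_i\xi_i^*\xi_i$. The triples
\[
\big(k,\ l,\ (\ip{\xi,x\xi y})_{(x,y)\in S}\big)\in L^1(A)\oplus L^1(A)\oplus\C^S
\]
form a convex set, since we may take direct sums of vectors. As $\psi$ is unital and trace preserving, the weak closure of this set contains $(1,1,(\tau(\psi(x)y))_S)$. By the Hahn--Banach theorem, so does the norm closure. Thus, for any $\kappa>0$, we can choose $\xi$ with $\|k-1\|_1<\kappa$ and $\|l-1\|_1<\kappa$ whose coefficients on $S$ are within $\kappa$ of the required values.

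\textbf{Step B}. We make the marginals exactly $1$.

Set $b_i=f(k)\xi_if(l)$ and $b=(b_i)$. By \eqref{eq: f},
\[
\sum_ib_ib_i^*\leq1,\qquad\sum_ib_i^*b_i\leq1,\qquad\|b-\xi\|\leq2\kappa^{1/2}.
\]
In particular $b_i\in A$. Take a maximal family $(c_j)$ of nonzero elements of $A$ such that
\[
p=1-\sum_ib_i^*b_i-\sum_jc_j^*c_j\geq0,\qquad
p'=1-\sum_ib_ib_i^*-\sum_jc_jc_j^*\geq0.
\]
It is countable, and $\tau(p)=\tau(p')$. Suppose that this number is positive. Since $A$ is a factor, there are $t>0$ and a nonzero partial isometry $v\in A$ with $tv^*v\leq p$ and $tvv^*\leq p'$. This contradicts maximality, so $p=p'=0$.

Let $(a_i)$ be the union of the two families. As $\kappa\to0$, both $\|b-\xi\|$ and $\sum_j\|c_j\|_2^2=1-\|b\|^2$ tend to $0$. Hence a small $\kappa$ gives the desired estimate.
\end{proof}

\begin{prop}\label{prop: inner}
For every $\vep>0$ there is $\delta>0$ with the following property. Let $\psi\colon\bM\to\bM$ be a Markov map with $\psi\prec L^2(\bM)$, and let $F\subset M$ be finite. If
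\[
\sum_{x\in F}d_\psi(x)^2\leq\delta\sum_{x\in F}\|x\|_2^2,
\]
then there is $u\in U(A)$ such that
\[
\sum_{x\in F}\|u\psi(x)u^*-x\|_2^2\leq\vep^2\sum_{x\in F}\|x\|_2^2.
\]
In particular, an automorphism of $\bM$ subordinate to $L^2(\bM)$ belongs to $\overline{\Int}(\bM)$.
\end{prop}

\begin{proof}
Choose $\delta\leq\min(\vep,1)/2$ such that $3\delta$ works for $\vep/2$ in Theorem \ref{thm: haagerup}. We may assume $\sum_F\|x\|_2^2=1$. In the $A$-bimodule $L^2(M)^F$, put $\xi=(\psi(x))_{x\in F}$ and $\eta=(x)_{x\in F}$. Then $\|\eta\|=1$ and $1-\delta\leq\|\xi\|\leq1$. Let $\xi'=\xi/\|\xi\|$.

Apply Lemma \ref{lem: stochastic} to the elements $(x,\psi(x)^*)$ with $x\in F$. The resulting family satisfies
\[
\sum_i\|a_i\xi'-\eta a_i\|^2
=2-\frac{2}{\|\xi\|}\,\Re\sum_{x\in F}\sum_i\tau(a_i^*xa_i\psi(x)^*).
\]
The right hand side can be made arbitrarily close to $2-2\|\xi\|\leq2\delta$. Theorem \ref{thm: haagerup} gives $u\in U(A)$ with $\|u\xi'-\eta u\|<\vep/2$. Since $\|\xi-\xi'\|\leq\delta$, we get $\|u\xi u^*-\eta\|<\vep$. The last assertion follows because an automorphism has zero defect.
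\end{proof}

\section{F\o lner type theorem}

We now construct Markov maps with small defect. We first find an almost central density whose marginal is exactly $\tau$, and then turn it into a projection by adding an auxiliary variable.

For a correspondence $H$ from $\bM$ to $\bN$ with normal form $\pi$ and $q=\pi(1)$, we set
\[
\cM=q(B(\ell^2)\oti N)q,\qquad\cA=q(B(\ell^2)\oti B)q.
\]
We write $\Tr$ for the trace $\Tr\oti\tau$ on these algebras and on their amplifications.

\begin{lem}\label{lem: day}
Suppose $L^2(\bM)\prec H\bt K$ for a correspondence $K$ from $\bN$ to $\bM$. For every finite $F\subset U(M)$ and $\vep>0$, there is $h\in L^1(\cA)_+$ such that
\[
\Tr(h\pi(x))=\tau(x)\quad(x\in M),\qquad
\|\pi(u)h\pi(u)^*-h\|_1<\vep\quad(u\in F).
\]
\end{lem}

\begin{proof}
The algebra $\cM$ acts on $H\oti_NK$ through the first factor and commutes with the right action of $M$. Let $\zeta\in(H\bt K)_0^\infty$. For right bounded $\xi,\xi'\in H_0$, for $\eta,\eta'\in K_0$ and for $T\in\cM$, we have
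\[
\ip{\eta,(\xi^*T\xi')\eta'}=\ip{\eta,(\xi^*(\id\oti E_B)(T)\xi')\eta'}.
\]
So the functional $T\mapsto\ip{\zeta,T\zeta}$ factors through $\id\oti E_B$, and it has a density $h_\zeta\in L^1(\cA)_+$. By \eqref{eq: normal}, there is $k_\zeta\in L^1(A)_+$ with $\Tr(h_\zeta\pi(x))=\tau(k_\zeta x)$ for all $x\in M$.

Take a net of such vectors with $\ip{\zeta,x\zeta y}\to\tau(xy)$. Along it, $\|\zeta\|\to1$ and $k_\zeta\to1$ weakly. Also $\|u\zeta u^*-\zeta\|\to0$ for every $u\in U(M)$. The functional on $\cM$ defined by $u\zeta u^*$ has density $\pi(u)h_\zeta\pi(u)^*$, so
\[
\|\pi(u)h_\zeta\pi(u)^*-h_\zeta\|_1\to0.
\]
Let $0<\kappa<1$. Taking convex combinations far out in the net, we get $h\in L^1(\cA)_+$ which is $\kappa$-invariant under $F$ and whose marginal $k$ satisfies $\|k-1\|_1<\kappa$.

Put $c=\pi(f(k))$. By \eqref{eq: f}, the marginal of $chc$ is $\min(k,1)$, and
\[
\|chc-h\|_1\leq2\|(1-c)h^{1/2}\|_2\|h^{1/2}\|_2\leq2(2\kappa)^{1/2}.
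\]
Since $A$ is a factor, $\pi$ embeds $A$ in $\cA$. Hence there is $h'\in L^1(\cA)_+$ with marginal $(1-k)_+$, and $\|h'\|_1<\kappa$. For small $\kappa$, the element $chc+h'$ has the required properties.
\end{proof}

Let $D$ be a II$_\infty$ factor. Fix an embedding $L^\infty(0,\infty)\subset D$ under which the trace is Lebesgue measure. For a semifinite algebra $(\mathcal S,\Tr)$ and $h\in L^1(\mathcal S)_+$, let $P_h\in\mathcal S\oti D$ be the projection given by the function $t\mapsto1_{(t,\infty)}(h)$.

\begin{lem}[Connes]\label{lem: connes}
Let $h,h'\in L^1(\mathcal S)_+$ have trace $1$. Then
\[
\Tr(P_h(T\oti1))=\Tr(hT)\quad(T\in\mathcal S),\qquad
\|P_h-P_{h'}\|_2^2\leq2\|h-h'\|_1^{1/2}.
\]
\end{lem}

\begin{proof}
The equality follows from $h=\int_0^\infty1_{(t,\infty)}(h)\,dt$. By \cite[Lemma 1.2.6]{Co},
\[
\int_0^\infty\|1_{(t,\infty)}(h)-1_{(t,\infty)}(h')\|_2^2\,dt
\leq\|h^{1/2}-h'^{1/2}\|_2\,\|h^{1/2}+h'^{1/2}\|_2.
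\]
Now apply the Powers--St\o rmer inequality.
\end{proof}

\begin{lem}\label{lem: compress}
Let $P\in\cA$ be a projection with $\Tr(P\pi(x))=\tau(x)$ for all $x\in M$. Then there is a Markov map $\phi\prec H$ such that
\[
d_\phi(u)^2=\tfrac12\|P-\pi(u)P\pi(u)^*\|_2^2\qquad(u\in U(M)).
\]
\end{lem}

\begin{proof}
Since $B$ is a factor and $\Tr(P)=1$, there is a column $v$ over $B$ with $v^*v=1$ and $vv^*=P$. Put $\phi(x)=v^*\pi(x)v$. This map is unital and completely positive. It preserves the trace by assumption, and it intertwines the expectations by \eqref{eq: normal}. The vector $v\in H_0$ shows that $\phi\prec H$. Finally, $\|\phi(u)\|_2^2=\Tr(P\pi(u)P\pi(u)^*)$, which gives the formula.
\end{proof}

\begin{thm}\label{thm: folner}
If $L^2(\bM)\prec H\bt K$ for some $K$, then $H\bt I_{\bN}$ has the F\o lner property.
\end{thm}

\begin{proof}
Let $F\subset U(M)$ be finite and $\vep>0$. Take $h$ from Lemma \ref{lem: day}, and let $D=R\oti B(\ell^2)$. The map $x\mapsto\pi(x)\oti1_D$ is a normal form of $(H\bt I_{\bN})^\infty$. By Lemma \ref{lem: connes}, the projection $P_h\in\cA\oti D$ satisfies the hypothesis of Lemma \ref{lem: compress} for this normal form. Conjugation by $\pi(u)\oti1$ carries $P_h$ to $P_{\pi(u)h\pi(u)^*}$. So we obtain a Markov map $\phi\prec H\bt I_{\bN}$ with $d_\phi(u)^2\leq\vep^{1/2}$ for $u\in F$. The theorem follows, because $d_\phi$ is a seminorm and the unitaries span $M$.
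\end{proof}

\section{Main theorem}

\subsection{Intertwining argument}
We choose Markov maps alternately in the two directions. At each step, Proposition \ref{prop: inner} lets us correct the new map by a unitary so that it nearly inverts the previous one. The correction does not change its defect.

\begin{thm}\label{thm: intertwine}
Let $H$ and $K$ be correspondences from $\bM$ to $\bN$ and from $\bN$ to $\bM$. Suppose that both have the F\o lner property and that
\[
H\bt K\prec L^2(\bM),\qquad K\bt H\prec L^2(\bN).
\]
Then there is an isomorphism $\theta\colon\bM\to\bN$ with $\theta\prec H$ and $\theta^{-1}\prec K$.
\end{thm}

\begin{proof}
Let $F$ be a finite subset of $M$ or of $N$ which contains $1$, and let $n\geq1$. By Proposition \ref{prop: inner}, we can fix $\delta(F,n)>0$ as follows. If a Markov map subordinate to the unit correspondence has defect less than $2\delta(F,n)$ on $F$, then after conjugation by a unitary of the smaller factor it is within $2^{-n}$ of the identity on $F$.

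Fix $\|\cdot\|_2$-dense sequences $(x_n)$ in $M$ and $(y_n)$ in $N$. We construct increasing finite sets $F_n\subset M$ and $G_n\subset N$, and Markov maps $\phi_n\prec H$ and $\psi_n\prec K$, such that
\begin{enumerate}
\item $1,x_n\in F_n$, $1,y_n\in G_n$, $\phi_n(F_n)\subset G_n$ and $\psi_n(G_n)\subset F_{n+1}$;
\item $d_{\phi_n}<\delta(F_n,n)$ on $F_n$, and $d_{\psi_n}<\delta(G_n,n)$ on $G_n$;
\item $\|\psi_n(\phi_n(x))-x\|_2<2^{-n}$ for $x\in F_n$;
\item $\|\phi_{n+1}(\psi_n(y))-y\|_2<2^{-n}$ for $y\in G_n$.
\end{enumerate}

Put $G_0=\emptyset$ and $F_1=\{1,x_1\}$, and choose $\phi_1$ by the F\o lner property. Suppose that $F_n$ and $\phi_n$ are given. Set $G_n=G_{n-1}\cup\phi_n(F_n)\cup\{y_n\}$. Choose $\psi\prec K$ whose defect on $G_n$ is less than both $\delta(F_n,n)$ and $\delta(G_n,n)$. By Lemma \ref{lem: subordinate}, $\psi\circ\phi_n\prec L^2(\bM)$. By \eqref{eq: defect}, its defect on $F_n$ is less than $2\delta(F_n,n)$. Hence there is $u\in U(A)$ such that $\psi_n=\Ad u\circ\psi$ satisfies (3).

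Next set $F_{n+1}=F_n\cup\psi_n(G_n)\cup\{x_{n+1}\}$. Choose $\phi\prec H$ whose defect on $F_{n+1}$ is less than both $\delta(G_n,n)$ and $\delta(F_{n+1},n+1)$. For the same reason, there is $v\in U(B)$ such that $\phi_{n+1}=\Ad v\circ\phi$ satisfies (4). This completes the induction.

For $x\in F_n$ we have
\begin{align*}
\|\phi_{n+1}(x)-\phi_n(x)\|_2
&\leq\|x-\psi_n(\phi_n(x))\|_2
+\|\phi_{n+1}(\psi_n(\phi_n(x)))-\phi_n(x)\|_2\\
&<2^{1-n}.
\end{align*}
Similarly $\|\psi_{n+1}(y)-\psi_n(y)\|_2<2^{1-n}$ for $y\in G_n$. All these maps contract both $\|\cdot\|$ and $\|\cdot\|_2$. Hence they converge pointwise to Markov maps $\theta\prec H$ and $\theta'\prec K$, which are mutually inverse by (3) and (4). The Schwarz inequality gives
\[
x^*x=\theta'(\theta(x^*x))\geq\theta'(\theta(x)^*\theta(x))\geq x^*x.
\]
So $\theta(x^*x)=\theta(x)^*\theta(x)$ for all $x$, and $\theta$ is a $*$-isomorphism. Since it intertwines $E_A$ and $E_B$, it carries $A$ onto $B$.
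\end{proof}

\subsection{Classification of pairs}
For a correspondence $H$ from $\bM$ to $\bN$, we put
\[
\widetilde H=J_{\bM}\bt H\bt I_{\bN}.
\]
This is a correspondence from $\bM\oti R$ to $\bN\oti R$.

\begin{thm}\label{thm: main}
Let $\bM$ and $\bN$ be pairs. Then $\bM\oti R\cong\bN\oti R$ if and only if there is a weakly invertible correspondence from $\bM$ to $\bN$.

More precisely, the relation $\widetilde H\sim L^2(\theta)$ defines a bijection between
\begin{enumerate}
\item the weakly invertible correspondences $H$ from $\bM$ to $\bN$, modulo $\sim$;
\item the isomorphisms $\theta\colon\bM\oti R\to\bN\oti R$, modulo $\overline{\Int}(\bM\oti R)$.
\end{enumerate}
The bijection is compatible with composition.
\end{thm}

\begin{proof}
We use Lemmas \ref{lem: continuity} and \ref{lem: IJ} throughout. They give $\widetilde H\bt\widetilde K\sim(H\bt K)^{\sim}$ for composable $H$ and $K$, and also $H\sim I_{\bM}\bt\widetilde H\bt J_{\bN}$.

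\textbf{Step A}. We construct $\theta$ from $H$.

Let $K$ be a weak inverse of $H$. Then
\[
\widetilde H\bt\widetilde K\sim L^2(\bM\oti R),\qquad
\widetilde K\bt\widetilde H\sim L^2(\bN\oti R).
\]
We also have $(J_{\bM}\bt H)\bt(K\bt I_{\bM})\sim L^2(\bM\oti R)$. Theorem \ref{thm: folner}, applied to $J_{\bM}\bt H$, shows that $\widetilde H$ has the F\o lner property. By symmetry, so does $\widetilde K$. Theorem \ref{thm: intertwine} and Lemma \ref{lem: subordinate}(4) give an isomorphism $\theta$ with $L^2(\theta)\prec\widetilde H$ and $L^2(\theta^{-1})\prec\widetilde K$. Moreover,
\[
\widetilde H\cong\widetilde H\bt L^2(\theta^{-1})\bt L^2(\theta)
\prec\widetilde H\bt\widetilde K\bt L^2(\theta)\sim L^2(\theta).
\]
Thus $\widetilde H\sim L^2(\theta)$.

\textbf{Step B}. We construct $H$ from $\theta$.

Put $H=I_{\bM}\bt L^2(\theta)\bt J_{\bN}$. Then $I_{\bN}\bt L^2(\theta^{-1})\bt J_{\bM}$ is a weak inverse of $H$, and $\widetilde H\sim L^2(\theta)$.

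\textbf{Step C}. We compare the two equivalence relations.

By the first paragraph, $H\sim H'$ if and only if $\widetilde H\sim\widetilde{H'}$. If $L^2(\theta)\sim L^2(\theta')$, then $\theta'^{-1}\circ\theta\prec L^2(\bM\oti R)$. By Proposition \ref{prop: inner}, it belongs to $\overline{\Int}(\bM\oti R)$. Conversely, if $\theta'^{-1}\circ\theta$ belongs to this group, then $L^2(\theta)\sim L^2(\theta')$ by Lemma \ref{lem: subordinate}(2) and (4). Compatibility with composition follows from the first paragraph.
\end{proof}

Taking $A=M$ and $B=N$, we obtain the statement for factors.

\begin{cor}\label{cor: factor}
Two II$_1$ factors $M$ and $N$ are weakly Morita equivalent if and only if $M\oti R\cong N\oti R$. In particular, weakly Morita equivalent McDuff factors are isomorphic. The group of weak equivalence classes of weakly invertible $M$-$M$-bimodules is isomorphic to $\Aut(M\oti R)/\overline{\Int}(M\oti R)$.
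\end{cor}

Recall that an inclusion $N\subset M$ is \emph{co-amenable} if $L^2(M)\prec L^2(\ip{M,e_N})$ as $M$-bimodules. Every finite index inclusion is co-amenable, whatever its standard invariant.

\begin{cor}\label{cor: coamenable}
Let $N\subset M$ be a co-amenable inclusion of II$_1$ factors. Suppose that
\begin{enumerate}
\item $L^2(M)\prec L^2(N)$ as $N$-bimodules;
\item $L^2(\ip{M,e_N})\prec L^2(M)$ as $M$-bimodules.
\end{enumerate}
Then $N\oti R\cong M\oti R$. Condition (1) holds if the diagonal embedding of $N$ in an ultrapower $N^\omega$ extends to $M$. Condition (2) holds if $(N'\cap M^\omega)'\cap M=N$.
\end{cor}

\begin{proof}
The compositions of ${}_ML^2(M)_N$ and ${}_NL^2(M)_M$ are $L^2(\ip{M,e_N})$ and ${}_NL^2(M)_N$. The latter contains $L^2(N)$. So Corollary \ref{cor: factor} applies. The sufficient condition for (1) follows from $L^2(N^\omega)\prec L^2(N)$. The one for (2) is proved in \cite[Section 3]{BMO}.
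\end{proof}

\begin{cor}
Let $M$ and $N$ be existentially closed II$_1$ factors. Then $M\cong N$ if and only if there are bimodules $H$ and $K$ with $L^2(M)\prec H\oti_NK$ and $L^2(N)\prec K\oti_MH$. In particular, $M\cong N$ whenever $N$ admits a co-amenable embedding into $M$.
\end{cor}

\begin{proof}
Existentially closed factors are McDuff \cite{GHS}. By a theorem of Ioana and Tan \cite{IT}, the standard bimodule of such a factor weakly contains every bimodule. So the opposite containments are automatic, and Corollary \ref{cor: factor} applies.
\end{proof}

\section{Classification of actions}

\subsection{Actions of compact Kac algebras}
Let $\G$ be a compact Kac algebra \cite{ES}, with function algebra $L^\infty(\G)$, coproduct $\Delta$, tracial Haar state $\mu$ and antipode $S$. An action on $M$ is a faithful normal unital $*$-homomorphism $\alpha\colon M\to M\oti L^\infty(\G)$ with $(\alpha\oti\id)\circ\alpha=(\id\oti\Delta)\circ\alpha$.

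We consider actions which preserve $\tau$ and whose fixed point algebra $M^\alpha$ is a factor. Such an action defines a pair $(M^\alpha\subset M)$, with conditional expectation $(\id\oti\mu)\circ\alpha$. Every minimal action on a II$_1$ factor is of this kind. Indeed, $(M^\alpha)'\cap M=\C$ implies that the normal conditional expectation onto $M^\alpha$ is unique. So $\tau=(\tau\oti\mu)\circ\alpha$, and this state is invariant.

\begin{defn}
Let $\alpha$ and $\beta$ be such actions on $M$ and $N$. A correspondence from $(M^\alpha\subset M)$ to $(N^\beta\subset N)$ is \emph{equivariant} if its normal form satisfies $(\id\oti\beta)\circ\pi=(\pi\oti\id)\circ\alpha$.
\end{defn}

Equivalently, the map $x\mapsto\xi^*\pi(x)\eta$ is equivariant for all right bounded $\xi,\eta\in H_0$. Compositions of equivariant correspondences are equivariant. We let $\G$ act trivially on $R$, so that $I_{\bM}$ and $J_{\bM}$ are equivariant.

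\begin{lem}\label{lem: equivariant}
A Markov map subordinate to an equivariant correspondence is equivariant.
\end{lem}

\begin{proof}
For $\omega\in L^\infty(\G)_*$, write $\alpha_\omega=(\id\oti\omega)\circ\alpha$, and similarly $\beta_\omega$. Invariance of $\tau$ gives
\[
\tau(\beta_\omega(z)y)=\tau(z\beta_{\omega\circ S}(y))\qquad(y,z\in N).
\]
Hence
\[
\ip{\xi,\alpha_\omega(x)\xi y}=\ip{\xi,x\xi\beta_{\omega\circ S}(y)}
\]
for right bounded $\xi\in H_0^\infty$, and by density for all $\xi\in H_0^\infty$. If $\phi\prec H$, we may pass to the limit and obtain
\[
\tau(\phi(\alpha_\omega(x))y)=\tau(\phi(x)\beta_{\omega\circ S}(y))=\tau(\beta_\omega(\phi(x))y).
\]
Thus $\phi\circ\alpha_\omega=\beta_\omega\circ\phi$ for every $\omega$.
\end{proof}

\begin{thm}\label{thm: kac}
Let $\G$ be any compact Kac algebra. Let $\alpha$ and $\beta$ be trace preserving actions of $\G$ with factorial fixed point algebras, for instance minimal actions on arbitrary II$_1$ factors. Then $\alpha\oti\id_R$ and $\beta\oti\id_R$ are conjugate by a trace preserving isomorphism if and only if there is an equivariant weakly invertible correspondence from $(M^\alpha\subset M)$ to $(N^\beta\subset N)$.
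\end{thm}

\begin{proof}
If $H$ is such a correspondence, then $\widetilde H$ is equivariant. The isomorphism $\theta\prec\widetilde H$ given by Theorem \ref{thm: main} is a conjugacy, by Lemma \ref{lem: equivariant}. Conversely, if $\theta$ is a conjugacy, then $I_{\bM}\bt L^2(\theta)\bt J_{\bN}$ is equivariant and weakly invertible.
\end{proof}

\subsection{Actions of discrete groups}
Let a countable group $\Gamma$ act on II$_1$ factors $M$ and $N$ by $\alpha$ and $\beta$. A \emph{covariant bimodule} is an $M$-$N$-bimodule $L$ with a unitary representation $U$ of $\Gamma$ such that
\[
U_g(x\xi y)=\alpha_g(x)U_g(\xi)\beta_g(y).
\]
Covariant bimodules are composed by using the diagonal representation. The unit is $L^2(M)$ with the representation implementing $\alpha$. Weak containment and weak invertibility are defined as in Definition \ref{defn: weak}, using the coefficients $\ip{\xi_i,xU_g(\xi_j)y}$.

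\begin{cor}\label{cor: group}
The actions $\alpha\oti\id_R$ and $\beta\oti\id_R$ of $\Gamma$ are cocycle conjugate if and only if there is a weakly invertible covariant $M$-$N$-bimodule.
\end{cor}

\begin{proof}
Let $u_g\in M\rtimes\Gamma$ and $v_g\in N\rtimes\Gamma$ be the canonical unitaries. For a covariant bimodule $L$, put $H(L)=\bigoplus_hLv_h$ and $H(L)_0=Lv_e$, with
\[
xu_g(\xi v_h)=(xU_g\xi)v_{gh},\qquad(\xi v_h)yv_k=(\xi\beta_h(y))v_{hk}.
\]
This is a correspondence from $(M\subset M\rtimes\Gamma)$ to $(N\subset N\rtimes\Gamma)$. It is equivariant for the dual actions. The assignment $L\mapsto H(L)$ preserves units and composition.

We claim that $L\prec L'$ if and only if $H(L)\prec H(L')$. For $\xi,\xi'\in L$ we have
\[
\ip{\xi,xu_g\xi'v_h^*y}=\delta_{g,h}\ip{\xi,xU_g(\xi')y}.
\]
So $L\prec L'$ means that the approximation in Definition \ref{defn: weak} is possible on the algebraic crossed products. It remains to extend it to their weak closures.

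The functionals $\ip{\eta_j,\,\cdot\,\eta_j}$ and $\ip{\eta_j,\eta_j\,\cdot\,}$ of the approximants factor through $E_M$ and $E_N$. Hence they converge weakly to those of $\xi_j$. As in Step A of Lemma \ref{lem: stochastic}, we may arrange that they converge in norm. Then $\|a\eta_j\|\to\|a\xi_j\|$ and $\|\eta_jb\|\to\|\xi_jb\|$ for all $a$ and $b$ in the crossed products. Strong$^*$ density and the Cauchy--Schwarz inequality now extend the approximation. This proves the claim.

If $L$ is weakly invertible, Theorem \ref{thm: kac} gives a conjugacy $\theta$ of the stabilized dual actions. It maps $M\oti R$ onto $N\oti R$, and $\theta(u_g)=w_gv_g$ with $w_g\in U(N\oti R)$. Thus $(\theta,w)$ is a cocycle conjugacy.

Conversely, let $(\theta,w)$ be a cocycle conjugacy. The correspondence in Step B of Theorem \ref{thm: main} is then $H(L)$, where $L=L^2(N\oti R)$ and $U_g\xi=w_g(\beta_g\oti\id)(\xi)$. Its weak inverse has the same form. By the claim, $L$ is weakly invertible.
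\end{proof}

\subsection{Minimal actions on the AFD factor}
We finally verify the hypotheses of Theorem \ref{thm: intertwine} in the situation of \cite{MT}. The statement below is theirs, and the proof is an equivariant form of Haagerup's argument. No extra copy of $R$ is needed here, because the auxiliary variable fits inside the fixed point algebra.

We use one elementary fact, the stability of minimal actions \cite[Lemma 7.3 and the beginning of the proof of Corollary 7.4]{MT}. If $\beta$ is a minimal action on a II$_1$ factor $N$ and $V\in B(\mathcal H)\oti L^\infty(\G)$ is a unitary representation, then there is a unitary $U\in B(\mathcal H)\oti N$ with
\begin{equation}\label{eq: eigen}
(\id\oti\beta)(U)=U_{12}V_{13}.
\end{equation}

\begin{thm}[Masuda--Tomatsu]
Any two minimal actions of a compact Kac algebra on $R$ are conjugate.
\end{thm}

\begin{proof}
Let $\alpha$ and $\beta$ act minimally on $M\cong R$ and $N\cong R$, and put $A=M^\alpha$ and $B=N^\beta$. Let $V$ be the canonical representation on $L^2(M)$, so that $V(x\oti1)V^*=\alpha(x)$. Choose $U$ as in \eqref{eq: eigen}. Then
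\[
\pi(x)=U(x\oti1)U^*\in B(L^2(M))\oti N
\]
is equivariant. Applying $\mu$ gives \eqref{eq: normal}, so $\pi$ defines an equivariant correspondence $H$. Define $\pi'$ and $K$ in the same way with the two actions exchanged. By Theorem \ref{thm: intertwine}, Lemma \ref{lem: equivariant} and symmetry, it suffices to prove that $H\bt K\prec L^2(\bM)$ and that $H$ has the F\o lner property.

Let $\mathcal P\subset M$ be the span of the spectral subspaces. It is a weakly dense $*$-subalgebra with $\alpha(\mathcal P)\subset\mathcal P\odot L^\infty(\G)$.

\textbf{Step A}. We prove $H\bt K\prec L^2(\bM)$.

The normal form of $H\bt K$ is $x\mapsto W(x\oti1\oti1)W^*$, where $W=(\id\oti\pi')(U)$. We have $(\id\oti\id\oti\alpha)(W)=W_{123}V_{14}$. Thus $W^*$ identifies $H\bt K$ with $L^2(M)\oti L^2(N)\oti L^2(M)$, where $M$ acts on the two outer legs. It carries $(H\bt K)_0$ into the space of fixed vectors of the representation $V_{14}V_{34}$.

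Haar averaging preserves $\mathcal P\odot L^2(N)\odot\mathcal P$. So it suffices to approximate the coefficients of finitely many vectors
\[
z=\sum_is_i\oti t_i\in\mathcal P\odot\mathcal P
\]
which are fixed by the tensor square of $V$. For such $z$ and $a\in A$, the element $z(a)=\sum_is_iat_i$ is fixed by $\alpha$, so it lies in $A$. For two such vectors,
\begin{align*}
\ip{z,xz'y}&=\sum_{i,k}\tau(s_i^*xs_k')\,\tau(t_i^*t_k'y),\\
\ip{z(a),xz'(a)y}&=\sum_{i,k}\tau\big(t_i^*\,a^*(s_i^*xs_k')a\,t_k'y\big).
\end{align*}
Since $A'\cap M=\C$, a convex combination of maps $\Ad a^*$ with $a\in U(A)$ approximates $\tau(\cdot)1$ in $\|\cdot\|_2$ on any given finite set. The corresponding convex combination of the second expression approximates the first. This proves the containment.

\textbf{Step B}. We find invariant almost central densities.

By Lemma \ref{lem: IJ} for the pair $(\C\subset\C)$, the bimodule $L^2(M)$ is weakly contained in $L^2(M)\oti L^2(M)$. Apply Lemma \ref{lem: day} to the pairs $(M\subset M)$ and $(\C\subset\C)$. We get positive trace class operators $h_n$ on $L^2(M)$ with $\Tr(h_nx)=\tau(x)$ and $\|[h_n,x]\|_1\to0$ for $x$ in a $\|\cdot\|_2$-dense subset of $M$. Any density $h$ with marginal $\tau$ satisfies
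\begin{equation}\label{eq: commutator}
\|[h,x]\|_1\leq2\|x\|_2,
\end{equation}
so the convergence holds for all $x\in M$.

The conditional expectation $\mathcal E(T)=(\id\oti\mu)(V(T\oti1)V^*)$ preserves $\Tr$, because $\Tr\oti\mu$ is a trace. Put $\bar h_n=\mathcal E(h_n)$. Then $\bar h_n\oti1$ commutes with $V$, and
\[
\Tr(\bar h_nT)=(\Tr\oti\mu)\big((h_n\oti1)V(T\oti1)V^*\big).
\]
In particular $\Tr(\bar h_nx)=\tau(x)$. If $x\in\mathcal P$ and $\alpha(x)=\sum_jx_j\oti c_j$, this formula and the tracial property of $\mu$ give
\[
\|[\bar h_n,x]\|_1\leq\sum_j\|c_j\|\,\|[h_n,x_j]\|_1\to0.
\]
By \eqref{eq: commutator}, $\|[\bar h_n,x]\|_1\to0$ for every $x\in M$.

\textbf{Step C}. We prove the F\o lner property.

The irreducible subfactor $B\subset N$ is of type II$_1$, so we may take $D=B\oti B(\ell^2)$ in Lemma \ref{lem: connes}. The projection $P_{\bar h_n}\in B(L^2(M))\oti D$ is fixed by $\beta$ and commutes with $V$. By \eqref{eq: eigen}, the projection
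\[
P_n=(U\oti1)P_{\bar h_n}(U\oti1)^*
\]
is also fixed by $\beta$. Hence it belongs to $B(L^2(M))\oti B\oti B(\ell^2)$. By Lemma \ref{lem: connes} and Step B,
\[
\Tr(P_n(\pi(x)\oti1))=\tau(x),\qquad\|[P_n,\pi(u)\oti1]\|_2\to0
\]
for $x\in M$ and $u\in U(M)$. Lemma \ref{lem: compress}, applied to $H^\infty$, shows that $H$ has the F\o lner property.
\end{proof}

\end{document}
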